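\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage{parskip}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Assumption}[Theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Convention}[Theorem]{Convention}
\newtheorem{Conclusion}[Theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{At most $Cq^2$ skew lines on the Hermitian surface (odd characteristic)}
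\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hermitian surface, skew lines, partial spread, foliation, line complex}

\begin{abstract}
Let $q$ be any power of an odd prime $p$. We prove that the Fermat surface of degree $q+1$ in characteristic $p$ contains at most $Cq^2$ pairwise skew lines, where $C$ is an absolute constant. Hence the largest partial spreads of $H(3,q^2)$, and the largest partial ovoids of $Q^-(5,q)$, have order of magnitude $q^2$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the way in which the classical bounds for lines on smooth surfaces in $\PP^3$ fail in small characteristic. For quartics, Rams and Sch\"utt proved that Segre's bound of $64$ lines holds outside characteristic $3$ \cite{RS,RS2}, whereas in characteristic $3$ the maximum is $112$, attained by the Fermat quartic \cite{RS3}. That quartic belongs to the series of Hermitian surfaces
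\[
X=\{x_0^{q+1}+x_1^{q+1}+x_2^{q+1}+x_3^{q+1}=0\}\subset\PP^3,
\]
where $q$ is a power of the characteristic $p$. The flecnodal divisor of $X$ degenerates for $q>2$, and $X$ carries $(q+1)(q^3+1)$ lines, the most possible for a smooth surface of its degree \cite{PRS}.

A smooth complex surface of degree $d\geq3$ has at most $2d(d-2)$ \emph{skew} lines by Miyaoka \cite{Mi}. Whether a bound of this order survives on $X$ is an old problem of finite geometry, where sets of skew lines on $X$ are called partial spreads of $H(3,q^2)$. A construction going back to Thas gives $(3q^2-q+2)/2$ skew lines, see \cite{B+,Co}. The upper bounds in the literature are $(q^3+q+2)/2$, due to De Beule, Klein, Metsch and Storme \cite{DKMS}, and $((2p^3+p)/3)^t+1$ for $q=p^t$, due to Ihringer, Sin and Xiang \cite{ISX}. For odd $p$ the latter exceeds $q^{2.68}$. We determine the order of magnitude:

\begin{Theorem}\label{thm}
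There is an absolute constant $C$ such that, for every odd prime power $q$, the Hermitian surface of degree $q+1$ contains at most $Cq^2$ pairwise skew lines.
\end{Theorem}

\begin{Corollary}\label{cor}
For $q$ odd and $n\geq2$, a partial ovoid of the elliptic quadric $Q^-(2n+1,q)$ has at most $2Cq^n$ points.
\end{Corollary}

The proof is by contradiction and does not compute $C$. It also leaves even $q$ open, since our treatment of quadratic line complexes needs $p\neq2$.

Our starting point is the logarithmic cotangent bundle, as in Miyaoka's work, together with Shepherd-Barron's version of Bogomolov instability \cite{SB}. We then use Wronskians in the manner of St\"ohr and Voloch \cite{SV} to prove an algebraicity statement resembling those of Bost and Bogomolov--McQuillan \cite{Bo,BM}. Lemma \ref{lem:plane} is in the spirit of Pardini's description of plane curves all of whose points are flexes \cite{Pa}.

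After some preparations in Section \ref{s:low}, we show in Section \ref{s:fol} that too many skew lines would be leaves of a foliation on $X$. Section \ref{s:cx} places the tangent lines of the foliation in a varying line complex of degree at most two. In Section \ref{s:typ} this complex turns out to consist of the lines meeting a line or touching a quadric. Sections \ref{s:lin} and \ref{s:quad} rule out the two cases by counting singular points of the foliation. Section \ref{s:ex} recalls a lower bound and derives Corollary \ref{cor}.

\begin{Convention}
The ground field $\KK$ is algebraically closed of odd characteristic $p$. We assume that Theorem \ref{thm} is false. Thus we have a sequence of surfaces $X$, each with a set $\Lambda$ of $N$ skew lines, such that $N/q^2\to\infty$. Then $q\to\infty$, and after discarding lines we may assume $N=o(q^3)$.

Fix a non-principal ultrafilter on the index set. All objects below are sequences, with the index suppressed. Assertions, limits and the symbols $o$, $O$ are understood along the ultrafilter. Integers independent of the index are called \emph{fixed}. A subset $\Lambda'\subset\Lambda$ is \emph{large} if $\#\Lambda'/q^2\to\infty$.
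\end{Convention}

\section{Forms of low degree}\label{s:low}

For a vector or a form $a$ and a power $r$ of $p$, we obtain $a^{[r]}$ by raising all coordinates or coefficients to the $r$-th power. Planes are identified with vectors through the dot product, so the tangent plane $T_x$ of $X$ at $x$ is $x^{[q]}$. We use the same letter for a linear subspace of $\PP^3$ and its cone, and write $G$ for the Grassmannian of lines. The hyperplane class $H$ and the lines $L\subset X$ satisfy
\[
H^2=q+1,\qquad K_X=(q-3)H,\qquad L^2=1-q .
\]
The degree of a divisor $A$ is $A.H$. The \emph{height} of a rational map from $X$ to a projective space is the degree of the linear system without fixed part which defines it.

Two facts will be used throughout. A form of degree at most $q$ which vanishes on $X$ is zero. A section of a line bundle of degree $O(q^2)$ which vanishes on a large set of lines is zero.

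\begin{Lemma}\label{lem:bog}
Let $\cE$ be a rank two bundle on $X$ with $c_1^2-4c_2>q^3/2$. Then $\cE$ has a saturated subsheaf $\cO(A)$ such that $\Delta=2A-c_1$ satisfies $\Delta^2\geq c_1^2-4c_2$ and $\Delta.H>0$.
\end{Lemma}

\begin{proof}
By \cite[Thm.~1]{SB}, a rank two bundle with $c_1^2>4c_2$ on a smooth projective surface becomes Bogomolov unstable after pull-back by some power $e\geq0$ of Frobenius. That is, the pull-back has a saturated invertible subsheaf whose class $\Delta$ satisfies $\Delta.H>0$ and $\Delta^2\geq p^{2e}(c_1^2-4c_2)$. Take $e$ minimal and suppose $e>0$. By Cartier descent the canonical connection does not preserve the subsheaf, so there is a non-zero map $\cO(\Delta)\to\Omega_X$. As $\Omega_X(2H)$ is globally generated, $\Delta.H\leq(K_X+2H).H=q^2-1$. The Hodge index theorem gives $\Delta^2<q^3$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:ext}
Let a rational map of height $e=o(q^2)$ be defined by a linear system of class $A$ without fixed part. Then it is given by coprime forms of degree $m\leq(1+o(1))e/q$, and $mH-A$ is effective of degree at most $m^2$.
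\end{Lemma}

\begin{proof}
The components of a general member $A$ are nef, because there are only finitely many negative curves of degree at most $e$. Filtering $\cO_A$ by components gives $h^0(\cO_A(mH))\leq(m+1)e$. Hence a non-zero form of degree $m=\lceil\sqrt{6e}\,\rceil=o(q)$ vanishes on $A$. As $X$ is projectively normal, the map is given by forms of degree $m$. Cancel their common factor and decrease $m$ accordingly. The fixed part $mH-A$ now lies in the intersection of two coprime forms of degree $m$, so $m(q+1)-e\leq m^2$.
\end{proof}

\begin{Lemma}\label{lem:elim}
Consider two ternary forms of fixed degrees, coprime over $\KK(x)$, whose coefficients are forms of degree $o(q)$ in $x$. A rational map $X\dashrightarrow\PP^2$ which annihilates both has height $o(q^2)$.
\end{Lemma}

\begin{proof}
Taking resultants, each ratio of coordinates satisfies a non-zero polynomial with coefficients of degree $o(q)$. Its polar divisor is bounded by the divisor of the leading coefficient.
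\end{proof}

\begin{Lemma}\label{lem:mult}
Let $g$ be a form of degree at most $q$ such that $g|_X$ has order $m\geq1$ along a curve $\Gamma$. Then each $\partial_ig|_X$ has order at least $m-1$ along $\Gamma$.
\end{Lemma}

\begin{proof}
It suffices to show that the multiplicity $\mu\geq1$ of $g$ along $\Gamma$ in $\PP^3$ is at least $m$. Otherwise the term of degree $\mu$ in $y$ of $g(x+y)$ vanishes on $T_x$ for $x\in\Gamma$, so it is divisible by $x^{[q]}\cdot y$. Since $x^{[q]}$ vanishes nowhere, the coefficients of the quotient are sections of $\cO_\Gamma(\deg g-\mu-q)$. Hence they are zero, which contradicts the definition of $\mu$.
\end{proof}

\begin{Lemma}\label{lem:poly}
\begin{enumerate}[(a)]
\item If $g(x,w)$ has degree less than $k$ in $x$ and $g(x,x^{[k]})=0$, then $g=0$.
\item Let $g(y,v)$ have bidegree $(m,n)$ and be invariant under $y\mapsto y+\epsilon v$. If $m>n$, then $g=0$. If $m=n$, then $g$ is a form of degree $m$ in $y\wedge v$.
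\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) follows by comparing monomials. In (b), the restriction of $g$ to a two-dimensional subspace is $(y\wedge v)^m$ times a form of degree $n-m$ in $v$. For $m=n$ it follows that $g$ defines a section of $\cO_G(m)$.
\end{proof}

\section{The foliation}\label{s:fol}

A surjection $\Omega_X(2H)\to I_Z\otimes\cO(\sigma)$ with $Z$ finite defines a foliation with singular locus $Z$. The images of the generators $x_idx_j-x_jdx_i$ are the Pl\"ucker coordinates of its tangent line $l(x)$. They give a morphism $l\colon X\setminus Z\to G$ with $x\in l(x)\subset T_x$. In particular $\sigma$ is nef, and $\deg Z\leq\sigma^2$.

\begin{Proposition}\label{prop:fol}
After discarding half of $\Lambda$, there is a foliation with $\sigma.H=(1+o(1))q^2$ such that, uniformly for $L\in\Lambda$,
\[
\sigma.L=o(q)\qquad\text{and}\qquad l(x)=L\ \text{ for }x\in L\setminus Z .
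\]
\end{Proposition}

\begin{proof}
Let $\Sigma$ be the sum of the lines in $\Lambda$. The bundle $\cE=\Omega_X(\log\Sigma)(H)$ has
\[
c_1=M:=(q-1)H+\Sigma,\qquad c_2=q^3+1-N\leq q^3 .
\]
The class $M$ is nef, with $M.H=q^2-1+N=o(q^3)$ and $M^2=(q-1)M.H$. Thus $M^2/q^3\to\infty$. Take $A$ from Lemma \ref{lem:bog} and put $B=M-A$, $y=B.M$. Then $y<M^2/2$, and the Hodge index theorem gives
\[
y(1-y/M^2)\leq B.(M-B)\leq c_2\leq q^3 .
\]
Hence $y\leq2q^3$, and then $y\leq(1+o(1))q^3$.

Let $I_Z\otimes\cO(\sigma)$ be the image of $\Omega_X(2H)\to\cE(H)\to\cO(B+H)$. As $B+H-\sigma$ is effective,
\[
(q-1)\,\sigma.H+\sigma.\Sigma=\sigma.M\leq y+H.M\leq(1+o(1))q^3 .
\]
Computing $c_2(\Omega_X(2H))$ gives
\[
(q+1)(q^2+1)=\sigma.((q+1)H-\sigma)+\deg Z\leq(q+1)\,\sigma.H .
\]
Therefore $\sigma.H=(1+o(1))q^2$ and $\sigma.\Sigma=o(q^3)$. At least half of the lines satisfy $\sigma.L\leq2\sigma.\Sigma/N=o(q)$. For such a line the twisted conormal bundle $\cO_L(q+1)$ maps to zero in $\cO_L(\sigma)$, so $L$ is tangent to the foliation.
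\end{proof}

Choose any plane at infinity. The \emph{direction} of a line is its point in that plane.

\begin{Lemma}\label{lem:two}
Let $g_1,g_2$ be forms of fixed degree in a direction $v$, with coefficients of degree $o(q)$ in $x$. Suppose that for a large set of lines $L$ both vanish whenever $x\in L$ and $v$ is the direction of $L$. Then they have a common factor over $\KK(x)$.
\end{Lemma}

\begin{proof}
Substituting the direction of $l(x)$ gives sections of line bundles of degree $O(q^2)$, and these must vanish. If $g_1,g_2$ were coprime, Lemma \ref{lem:elim} would give $\sigma.H=o(q^2)$.
\end{proof}

\subsection{Osculation}

Modulo the $q$-th power of the maximal ideal at $x$, the surface $X$ agrees with $T_x$, and its tangent plane is constant. Thus, in an affine chart, the following statement makes sense.

\begin{Lemma}\label{lem:straight}
Let $v$ be a local generator of the foliation on $X\setminus Z$. For every fixed $n$ we have $l(x+\epsilon v(x))\equiv l(x)$ modulo $\epsilon^n$.
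\end{Lemma}

\begin{proof}
Assume the claim for $n$. Consider the $2\times2$ minors formed from the Pl\"ucker vectors of $l(x+\epsilon v)$ and $l(x)$. Their coefficients of $\epsilon^n$ define sections of $\cO(2\sigma+n(\sigma-2H))$. These vanish on all lines of $\Lambda$, so they are zero.
\end{proof}

Put $D=qH-\sigma$, so that $D.H=o(q^2)$. The conormal bundle of the foliation is $\cO(D-H)$. The planes containing $l(x)$ form a saturated, hence locally free, subsheaf $\cV\subset\cO_X^4$. Its nowhere vanishing element $x^{[q]}$ gives
\begin{equation}\label{eq:V}
0\to\cO(-qH)\to\cV\to\cO(D)\to0 .
\end{equation}
Let $\cT\subset\cO_X^4$ be the rank three bundle with fibres $T_x$. It has $c_1(\cT)=-qH$. A local section $\Theta$ of $S^n\cT$ is a form of degree $n$ in a variable plane $\zeta$ which is invariant under $\zeta\mapsto\zeta+\tau x^{[q]}$.

On $X\setminus Z$, choose locally a plane $\zeta(x)\supset l(x)$ other than $T_x$. For fixed $j$, let $\cF_n^j\subset S^n\cT$ consist of those $\Theta$ for which
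\begin{equation}\label{eq:taylor}
(x,x')\mapsto\Theta(x)(\zeta(x'))
\end{equation}
vanishes to order at least $j$ along the diagonal of $X\times X$. This does not depend on the choice of $\zeta$. The term of order $j$ lies in $S^j\Omega_X(-nD)$. By Lemma \ref{lem:straight} it is invariant under translation along $l(x)$, so it lies in the $j$-th power of the conormal bundle:
\begin{equation}\label{eq:gr}
\cF_n^j/\cF_n^{j+1}\hookrightarrow\cO\bigl(j(D-H)-nD\bigr).
\end{equation}

\subsection{Focal points}

For $n=1$ we have $\cF_1^1=l$. The function $x\cdot\zeta(x')=(x-x')\cdot\zeta(x')$ has a nowhere vanishing linear term. Hence on $X\setminus Z$
\[
l=x\oplus\nu,\qquad \nu:=\cF_1^2\cong\cO(H-\sigma).
\]
We call $\nu(x)$ the \emph{focal point}. The image of the differential of $l$ in $\operatorname{Hom}(l,\KK^4/l)$ is spanned by a homomorphism with kernel $\nu$ and image $T_x/l$.

For $L\in\Lambda$, the restriction of $\nu$ extends to a morphism $\nu_L\colon L\to L$ of degree less than $\sigma.L=o(q)$. Since $\nu(x)\neq x$ outside $Z$, \emph{every fixed point of $\nu_L$ lies in $Z$}.

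\begin{Lemma}\label{lem:count}
Let $S$ be a surface of degree $s\leq q$. The set of lines in $\Lambda$ which contain at least $s/3$ points of $Z\cap S$ is not large.
\end{Lemma}

\begin{proof}
A general member of the linear system defining $l$ contains $Z$ and meets $S$ properly. So $\#(Z\cap S)\leq s\,\sigma.H=O(sq^2)$, and the lines are disjoint.
\end{proof}

\section{Line complexes}\label{s:cx}

Let $\mathbb K$ be the ultraproduct of the fields $\KK(X)$. Over $\mathbb K$, put $\cI_n=\bigcap_j\cF_n^j$, with $j$ running through the fixed integers. Then $\cI=\bigoplus\cI_n$ is the homogeneous kernel of the homomorphism $\operatorname{Sym}\cT\to\mathbb K[[\epsilon_1,\epsilon_2]]$ obtained by expanding \eqref{eq:taylor}. It is a prime ideal in three variables and stays prime over $\overline{\mathbb K}$. It is not the ideal of a point, because $\cI_1\subset\nu$. So either $\cI=0$, or $\cI$ is generated by an absolutely irreducible form $\Theta$ of some fixed degree $b$.

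\begin{Definition}
Let $q=rk$ with $r\to\infty$. A \emph{complex of level $r$} is a non-zero section $\Omega(x;\cdot)$ of a fixed power of $\cO_G(1)$, whose coefficients are forms of degree $\delta=o(k)$ in $x$. It is \emph{admissible} if $\Omega(x)^{[r]}$ vanishes at $l(x)$ for all $x\in X\setminus Z$.
\end{Definition}

As $k=o(q)$, Lemma \ref{lem:poly}(a) has the following consequence.
\begin{equation}\label{eq:indep}
\parbox{0.85\textwidth}{If $g(x,w)$ has degree $o(k)$ in $x$ and fixed degree in $w$, and $g(x,x^{[k]})$ vanishes on $X$, then $g=0$.}
\end{equation}
Write $\Omega|_w$ for the form $\zeta\mapsto\Omega(w\cap\zeta)$, the restriction of $\Omega$ to the lines in the plane $w$. By \eqref{eq:indep}, $\Omega^{[r]}|_{T_x}$ is non-zero on $X$. If $\Omega$ is admissible, this form lies in $\cI$, since its coefficients are constant to order $r$.

\begin{Proposition}\label{prop:cx}
We have $\cI\neq0$ and $b\leq2$, and there is an admissible complex of degree $b$.
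\end{Proposition}

We begin with two criteria for the existence of an admissible linear complex.

\begin{Lemma}\label{lem:plane}
Suppose that a rational map $\Pi$ of height $o(q^2)$ assigns to $x$ a plane containing $l(x)$. Then there is an admissible linear complex $\Omega$ such that the linear form $v\mapsto\Omega^{[r]}(x\wedge v)$ has coprime coefficients. The coefficients of $\Omega$ are either constant or not all $p$-th powers. In particular $\cI\neq0$ and $b=1$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:ext}, $\Pi$ is given by a vector $a$ of coprime forms of degree $o(q)$. It satisfies $a\cdot x=0$. Write
\[
a(x+\epsilon v)\cdot v=\sum_n\epsilon^n\omega_n(x,v).
\]
Each $\omega_n$ vanishes when $x$ and $v$ lie on the same line of $\Lambda$, and $\omega_0$ is irreducible. Lemma \ref{lem:two}, with a general plane at infinity, shows that $\omega_0$ divides $\omega_n$ for fixed $n$. Comparing degrees in $x$, we find $\omega_n=0$ for fixed $n\geq1$.

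Hence, for fixed $m$, the part of $a(x+y)\cdot v$ of degree $m$ in $y$ is invariant under $y\mapsto y+\epsilon v$. By Lemma \ref{lem:poly}(b) it is alternating for $m=1$ and zero for $m\geq2$. So the matrix $(\partial_ia_j)$ is alternating, and the Taylor expansions of its entries have no terms of fixed positive degree. Thus $\partial_ia_j=\Omega_{ij}^r$ with $r\to\infty$. We take $r=q$ if the matrix is constant, and $r$ maximal otherwise. Differentiating $a\cdot x=0$ gives $a\cdot v=\sum\Omega_{ij}^rx_iv_j$, as required.
\end{proof}

Call $D$ \emph{thin} if it is numerically equivalent to $R_+-R_-$, where $R_\pm$ are effective $\Q$-divisors of degree $o(q^2)$.

\begin{Lemma}\label{lem:thin}
If $D$ is thin, then the hypothesis of Lemma \ref{lem:plane} holds.
\end{Lemma}

\begin{proof}
We may assume that $R_+$ and $R_-$ have no common component. Since $\sigma.R_-\geq0$,
\[
0\leq R_+.R_-\leq R_-^2+o(q^3).
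\]
The Hodge index theorem gives $R_-^2\leq o(q^3)$, so both $R_+.R_-$ and $R_-^2$ are $o(q^3)$. Put $R=\lfloor R_+\rfloor$. Every irreducible curve has $\Gamma^2\geq-q\deg\Gamma$ by adjunction, so $(R_+-R)^2\geq-o(q^3)$. Altogether
\[
(D-R)^2\geq-o(q^3),\qquad (D-R).H=o(q^2).
\]
The preimage $\cV'$ of $\cO(D-R)$ in \eqref{eq:V} therefore has
\[
c_1^2-4c_2=(qH+D-R)^2\geq(1-o(1))q^3,\qquad c_1.H=-(1+o(1))q^2 .
\]
Lemma \ref{lem:bog} and the Hodge index theorem give $\cO(A)\subset\cV'$ with $(2A-c_1).H\geq(1-o(1))q^2$. Then $-A.H\leq o(q^2)$, and $\cO(A)\subset\cV$ defines $\Pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cx}]
Fix $n$ and put $s_n=\binom{n+2}2$. The space $\cI_n$ equals $\cF_n^j$ for some fixed $j$, so we may regard it as a saturated subsheaf. By \eqref{eq:gr}, the Wronskian class
\begin{equation}\label{eq:W}
\sum_{j\in J}(j-n)\,D-c_1(S^n\cT/\cI_n)\quad\text{is effective}.
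\end{equation}
Here $J$ is the set of jumps of the filtration. It consists of $\operatorname{rk}(S^n\cT/\cI_n)$ distinct fixed non-negative integers.

Suppose $\cI=0$. The coefficient of $D$ is at least $s_nn(n-1)/4$, and $c_1(S^n\cT)=-ns_nqH/3$. Hence $D+\frac{4q}{3(n-1)}H$ is $\Q$-effective for every fixed $n\geq2$. So $D$ is thin, and Lemmas \ref{lem:thin} and \ref{lem:plane} give a contradiction.

Thus $\cI=(\Theta)$. Write $\cI_b=\cO(-B)$, so that $\cI_n=S^{n-b}\cT(-B)$ outside a finite set. Dividing \eqref{eq:W} by $s_{n-b}$ shows that
\begin{equation}\label{eq:W2}
a_nD+b_nqH-B\quad\text{is $\Q$-effective},
\end{equation}
where $a_n,b_n$ are independent of the index. As $\#J=s_n-s_{n-b}\sim bn$, we have for $n\to\infty$
\[
\liminf a_n\geq b(b-2),\qquad b_n=\frac{ns_n-(n-b)s_{n-b}}{3s_{n-b}}\longrightarrow b .
\]
In particular $B.H\leq(b+o(1))q^2$.

Hasse derivatives in $x$ of fixed order $i$ preserve $S^b\cT$ and map $\cF_b^{j+i}$ to $\cF_b^j$. So they preserve $\cI_b$. If we normalize one coefficient of $\Theta\in S^b(\mathbb K^4)$ to be $1$, those of positive order annihilate $\Theta$. Hence $\Theta=\Theta_0^{[r]}$ for some $r\mid q$ with $r\to\infty$. The map $\Theta_0$ has height $B.H/r$. By Lemma \ref{lem:ext} we may take its coefficients to be forms of degree $m\leq(b+o(1))k$, and
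\begin{equation}\label{eq:B}
rmH-B\quad\text{is effective of degree at most }rm^2=o(q^2).
\end{equation}
The invariance of $\Theta_0(x;\zeta)$ under $\zeta\mapsto\zeta+\tau x^{[k]}$ holds on $X$, hence identically. Expand
\[
\Theta_0=\sum_\mu x^\mu\,\Theta_\mu(x^{[k]},\zeta),\qquad \mu\in\{0,\dots,k-1\}^4 .
\]
Every $\Theta_\mu(w,\zeta)$ is invariant under $\zeta\mapsto\zeta+\tau w$. If it is non-zero, its degree in $w$ is at least $b$ by Lemma \ref{lem:poly}(b). Since $m<(b+1)k$, that degree equals $b$, and $\Theta_\mu$ is a form in $w\wedge\zeta$. So $\Theta_0=\Omega|_{x^{[k]}}$ for a complex $\Omega$ of degree $b$ with $\delta=m-bk=o(k)$. It is admissible because $\Theta\in\cF_b^1$.

Finally, suppose $b\geq3$, so that $a_n\geq1$ for large fixed $n$. As $rm=(b+o(1))q$, \eqref{eq:B} shows that the class in \eqref{eq:W2} has degree $(b_n-b+o(1))q^2$. It also shows that $B-b_nqH$ is a difference of effective $\Q$-divisors of degree at most $(|b_n-b|+o(1))q^2$. Letting $n$ grow, we see that $D$ is thin. Then $b=1$, a contradiction.
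\end{proof}

\section{Typical lines}\label{s:typ}

Let $\Omega$ be an admissible complex of degree $b$ and level $r$. For $L\in\Lambda$ put $\ell=L^{[1/r]}$. Then
\[
\Omega(x;\ell)=0\qquad\text{and}\qquad x^{[k]}\in\ell^\perp\qquad\text{for all }x\in L .
\]
Forms and rational functions on $\PP^3$ of degree $O(\delta)$ will be called \emph{small}. The small rational functions form a field $F$, which is closed under partial derivatives.

On the set of pairs (index, line in $\Lambda$), choose an ultrafilter containing all sets which comprise a proportion $1-o(1)$ of the lines. A property holds for the \emph{typical line} if it holds on a member of this ultrafilter. In that case it holds for a large set of lines. Let $E$ be the corresponding ultraproduct of the fields $\KK(L)$. A non-zero form of degree $o(q)$ does not vanish on the typical line, so restriction embeds $F$ in $E$. We regard $\ell$ as a point of $G(E)$.

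\begin{Lemma}\label{lem:gen}
The hypersurface $\{\Omega=0\}\subset G_F$ is geometrically integral, and $\ell$ is a generic point of it.
\end{Lemma}

\begin{proof}
For independent variables $x,w$ the form $\Omega|_w$ is absolutely irreducible, since $\Theta$ is. This gives the first claim.

Let a form $\Omega'$ over $F$ vanish at $\ell$, and clear denominators. Then $\Omega'(x)^{[r]}(l(x))$ vanishes on a large set of lines, hence on $X$. So $\Omega'^{[r]}|_{T_x}$ lies in $\cI$ and is divisible by $\Omega^{[r]}|_{T_x}$. Divisibility is expressed by the vanishing of minors. Taking $r$-th roots and using \eqref{eq:indep}, we find that $\Omega|_w$ divides $\Omega'|_w$ for the generic plane $w$. Thus $\Omega'$ vanishes on $\{\Omega=0\}$.
\end{proof}

\begin{Lemma}\label{lem:rank}
On the typical line, the differential $d_\ell\Omega(x)\in T_\ell^*G=\ell\otimes\ell^\perp$ has the form
\[
d_\ell\Omega=g\,\alpha\otimes\beta .
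\]
Here $g\neq0$ is a form on $L$, and $\alpha\colon L\to\ell$, $\beta\colon L\to\ell^\perp$ are morphisms, all of degree at most $\delta$. Moreover $\nu_L=\alpha^{[r]}$.
\end{Lemma}

\begin{proof}
The differential is non-zero by Lemma \ref{lem:gen}. Differentiating $\Omega^{[r]}(l)=0$ on $X$ shows that $(d_\ell\Omega)^{[r]}$ maps to zero in $(L/\nu_L)\otimes(L^\perp/x^{[q]})$. In a coordinate $t$ on $L$ this reads $A(t)+B(t)t^q=0$, where $A,B$ are the coordinates of its image in $(L/\nu_L)\otimes L^\perp$. Their degrees are at most $r\delta+\deg\nu_L<q$. So $A=B=0$, that is, $(d_\ell\Omega)^{[r]}\in\nu_L\otimes L^\perp$.
\end{proof}

\begin{Proposition}\label{prop:cases}
The admissible complex $\Omega$ can be chosen to be one of the following.
\begin{enumerate}[(i)]
\item \emph{Linear case:} $\Omega(x;\ell)=\kappa(x)\wedge\ell$ for a line $\kappa(x)$, and the plane $a=\kappa^{[r]}\wedge x$ has coprime coordinates.
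\item \emph{Quadratic case:} $\Omega(x;\ell)=\det(Q(x)|_\ell)$ for a quadratic form $Q(x)$ with $\det Q\neq0$.
\end{enumerate}
The coefficients of $\kappa$, respectively $Q$, are coprime and not all $p$-th powers. In particular $\delta\geq1$, so $k\to\infty$ and $p\mid k$.
\end{Proposition}

\begin{proof}
Let $\langle\ ,\ \rangle$ be the Pl\"ucker pairing. On $T^*_\ell G$ it induces the determinant, up to a scalar. If $b=1$, apply Lemma \ref{lem:plane} to the plane $\Omega^{[r]}(x\wedge\cdot)$ and take the complex it provides. Lemma \ref{lem:rank} gives $\langle\kappa,\kappa\rangle=0$, so $\kappa$ is a line.

Let $b=2$, and write $\Omega=\langle A\ell,\ell\rangle$ with $A$ self-adjoint over $F$. By Lemmas \ref{lem:gen} and \ref{lem:rank}, $\langle A\ell,A\ell\rangle$ vanishes on the complex. So $A^2$ is a linear combination of $A$ and $1$. After subtracting a scalar from $A$, we have $A^2=c\in F$.

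Suppose $c=0$. Since the complex is geometrically integral, $A$ has rank $3$, and $\ker A=\operatorname{im}A$ is isotropic. This space is spanned by the lines in a plane or by the lines through a point $\rho$. In the first case $\Omega$ depends only on the point where a line meets that plane, so $\Omega|_w$ is geometrically reducible, which is impossible. In the second case $\Omega$ is a non-degenerate ternary form in the plane spanned by the line and $\rho$. The line $l(x)$ does not pass identically through $\rho^{[r]}$, as its height is not $o(q^2)$. So $l(x)$ and $\rho^{[r]}$ span a plane $\Pi$. It satisfies the equation given by $\Omega^{[r]}$ as well as $\Pi\cdot x=0$. Lemmas \ref{lem:elim} and \ref{lem:plane} now give $b=1$, a contradiction.

Hence $c\neq0$. Over $\overline F$ the two eigenspaces of $A$ are orthogonal and non-degenerate, and by integrality both have dimension $3$. They cut out on $G$ the two reguli of a smooth quadric $Q$. The equation $\Omega(\ell)=0$ says that the components of $\ell$ in the eigenspaces are isotropic, which means that $\ell$ touches $Q$. The discriminant of the cone of the complex at a variable point $y$ is a non-zero multiple of $Q(y)^2$. As $p\neq2$, it follows that $Q$ is defined over $F$. We take its coefficients coprime. As long as they are non-constant $p$-th powers, we extract the root and replace $r$ by $pr$.

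It remains to exclude that $\kappa$ or $Q$ is constant. Note that $\alpha$ is the point where $\ell$ meets $\kappa$, respectively touches $Q$. In the constant case $\nu_L$ is therefore constant. Its value lies in $Z$, and on a plane or quadric independent of $L$. This contradicts Lemma \ref{lem:count}.
\end{proof}

In the two cases, $\beta$ is the plane spanned by $\kappa$ and $\ell$, respectively the tangent plane of $Q$ at $\alpha$. We will look for points of $Z$ among the zeros of the binary form
\[
\pi=\beta(x)\wedge x^{[k]},\qquad x\in L .
\]

\begin{Lemma}\label{lem:sep}
If $d\beta\neq0$, then $\pi$ has at least $k-\delta$ distinct zeros.
\end{Lemma}

\begin{proof}
The form $\pi$ is non-zero of degree $k+\deg\beta$. Choose a coordinate with no zero at infinity and write $\pi=\beta_0t^k-\beta_1$. Then $\gcd(\pi,\pi')$ divides $\beta_0\pi'-\beta_0'\pi=\beta_0'\beta_1-\beta_0\beta_1'$, which is non-zero of degree at most $2\deg\beta$.
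\end{proof}

From now on the plane at infinity is $x_0=0$, and $v\in\PP^2(E)$ is the direction of the typical line.

\section{Proof of Theorem \ref{thm} in the linear case}\label{s:lin}

\begin{Assumption}
The complex $\Omega$ is as in Proposition \ref{prop:cases}(i).
\end{Assumption}

The direction $v$ satisfies $a_1v_1+a_2v_2+a_3v_3=0$. Since $a\cdot x=0$, a common factor of $a_1,a_2,a_3$ divides $x_0$. So the primitive part of this equation has coefficients of degree at least $r\delta$, and it divides no non-zero form with small coefficients. By Lemma \ref{lem:two}, $v$ is a generic point of $\PP^2$ over $F$.

View $\kappa$ as an alternating matrix, so that $\kappa w$ is the point where $\kappa$ meets the plane $w$. Put $\eta=\kappa x^{[k]}$. Since $\cI_1=\nu$, we have $\nu=\eta^{[r]}$. Let $R$ be the divisorial part of the zeros of $\eta$ on $X$. All other zeros lie in $Z$, and $\sigma-H=r((k+\delta)H-R)$. By Proposition \ref{prop:fol},
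\begin{equation}\label{eq:RL}
R.L=(1+o(1))k .
\end{equation}

\subsection{The case $d\beta\neq0$}

Along a component $\Gamma$ of $R$, both $x$ and $\kappa^{[r]}$ lie in $T_x$. So $a$ is a multiple of $x^{[q]}$ by a section of $\cO_\Gamma(r\delta+1-q)$, which forces $a|_\Gamma=0$.

On $L$ we have $\eta=g\pi\alpha$ up to a constant. Let $x$ be one of the at least $k-2\delta$ zeros of $\pi$ with $g(x)\neq0$. If $x\notin R$, then $x\in Z$. If $x\in R$, then $a(x)=0$, so $x$ is the point $\kappa^{[r]}\cap L=\nu_L(x)$, and again $x\in Z$. All these points lie on the surface of degree $k+\delta$ defined by a non-zero coordinate of $\eta$. This contradicts Lemma \ref{lem:count}.

\subsection{The case $d\beta=0$}

The derivative of the line $\kappa$ is a linear map $\theta\colon F^3\to\operatorname{Hom}(\kappa,F^4/\kappa)$. It is non-zero, because the coefficients of $\kappa$ are coprime and not all $p$-th powers. Differentiating $\kappa\beta=0$ along $L$ shows that $\theta(v)$ has image $\beta/\kappa$. As $v$ is generic, all values of $\theta$ have rank at most one. They have no common image, since $\beta$ is transcendental over $F$ by Lemma \ref{lem:gen}. Hence they form the two-dimensional space of maps which kill some point $\rho\in\kappa$ defined over $F$.

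Normalize a coordinate of $\rho$ to be $1$, and choose $0\neq e\in\kappa$ with that coordinate zero. Then $d\rho=\vartheta e$ for a $1$-form $\vartheta$. Differentiating gives $\vartheta\wedge de\equiv0$ modulo $\kappa$. The two components of $de$ modulo $\kappa$ are independent, so $\vartheta=0$. Thus $\rho$ is given by small forms which are $p$-th powers, and
\[
\rho\cdot x^{[k]}=h^p,\qquad h\neq0,\qquad\deg h=k/p+O(\delta).
\]
Let $\kappa_{ij}$ be a non-zero entry of $\kappa$. Then $h\kappa_{ij}$ vanishes on every component of $R$.

Next we bound the multiplicities in $R$. Since the values of $\theta$ have no common image, the matrices $\kappa,\partial_0\kappa,\dots,\partial_3\kappa$ have no common kernel. By Cramer's rule there is a small form $\Delta\neq0$ such that the coordinates of $\Delta x^{[k]}$ lie in the ideal generated by those of $\eta$ and of the vectors $\partial_i\eta=(\partial_i\kappa)x^{[k]}$. If $\Gamma$ has multiplicity $m$ in $R$, Lemma \ref{lem:mult} shows that $\Delta|_X$ has order at least $m-1$ along $\Gamma$.

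Therefore $R\leq\operatorname{div}(\Delta h\kappa_{ij})$. The typical line is not contained in this divisor, so $R.L\leq k/p+O(\delta)$. This contradicts \eqref{eq:RL}. \qed

\section{Proof of Theorem \ref{thm} in the quadratic case}\label{s:quad}

\begin{Assumption}
The complex $\Omega$ is as in Proposition \ref{prop:cases}(ii).
\end{Assumption}

Let $P(x;w)$ be the quadratic form in $w$ given by the adjugate of $Q(x)$. Some $\partial_iP$ is not proportional to $P$. Otherwise the ratios of the coefficients of $P$, and hence of $Q$, would be $p$-th powers. Put
\[
\psi=x^tQ(x)^{[r]}x,\qquad\chi=P(x;x^{[k]}).
\]
Both have degree $o(q)$ and are non-zero by Lemma \ref{lem:poly}(a). Let $S$ be the product of the distinct prime factors of $\psi$ which do not divide $\det Q$. The gradient of $\psi$ is $2Q^{[r]}x$, so each of them is a simple factor of $\psi$.

\begin{Lemma}\label{lem:S}
We have $\chi=cS$ for a small form $c$. In particular $\deg S=2k+O(\delta)$.
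\end{Lemma}

\begin{proof}
We first bound the multiple factors of $\chi$. They divide $\partial_i\chi=(\partial_iP)(x;x^{[k]})$, with $i$ as above. For a general point $x$, the quadrics $P(x;\cdot)$ and $\partial_iP(x;\cdot)$ meet in a curve which avoids $x^{[k]}$. For a general line $\lambda\ni x$, the line $\lambda^{[k]}$ misses this curve. So the resultant of the restrictions of $P$ and $\partial_iP$ to $\lambda^{[k]}$ is a non-zero form of degree $O(\delta)$ on $\lambda$. It is divisible by $\gcd(\chi,\partial_i\chi)|_\lambda$. Hence the quotient of $\chi$ by its radical is small.

On $X$, the restriction of $Q^{[r]}$ to $l$ has a kernel vector $e_1$. In a basis $e_1,x,e_2$ of $T_x$, the determinant of $Q^{[r]}|_{T_x}$ is $-\psi\,Q^{[r]}(e_1,e_2)^2$. Up to squares this determinant is also $P^{[r]}(x^{[q]})=\chi^r$. As $r$ is odd, $\psi\chi$ is a square in the fraction field of the homogeneous coordinate ring of $X$. That ring is normal and $\deg\psi\chi<q$, so $\psi\chi$ is the square of a polynomial.

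Apart from factors of $\det Q$, the prime factors of odd multiplicity in $\chi$ are therefore exactly those of $S$. Together with the first step, this proves the lemma.
\end{proof}

The direction $v$ satisfies $\psi\,Q^{[r]}(v)-Q^{[r]}(x,v)^2=0$. This ternary form has discriminant $x_0^2\psi^2\det Q^{[r]}$, so it is irreducible over $\KK(x)$. The cube of its content divides the discriminant. So the content is prime to the factors of $S$ other than $x_0$, and these divide the discriminant of the primitive part. The coefficients of the primitive part are thus not small. By Lemma \ref{lem:two}, $v$ is again generic over $F$.

By Lemma \ref{lem:gen}, $\ell$ is a generic tangent line of $Q$. Dually, $\ell^\perp$ is a generic tangent line of $P$, with point of contact $\beta$. On $L$ we therefore have
\begin{equation}\label{eq:sq}
Q(y)=g_1(\alpha\wedge y)^2\quad(y\in\ell),\qquad P(w)=g_2(\beta\wedge w)^2\quad(w\in\ell^\perp),
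\end{equation}
with non-zero forms $g_1,g_2$ of degree $O(\delta)$.

\subsection{The case $d\beta\neq0$}

By \eqref{eq:sq}, $\chi|_L=g_2\pi^2$ and $\psi|_L=g_1^r(\nu_L(x)\wedge x)^2$. Lemma \ref{lem:sep} provides $k-O(\delta)$ zeros of $\pi$ at which $cg_1$ does not vanish. They lie on $S$ by Lemma \ref{lem:S}. So they are zeros of $\psi$, hence fixed points of $\nu_L$, hence points of $Z$. This contradicts Lemma \ref{lem:count}.

\subsection{The case $d\beta=0$}

Work in the chart $x_0=1$ and put $u=\chi/\psi$. The zeros and poles of $u$ lie on $c\det Q=0$, so the $1$-form $du/u$ is defined over $F$. For a constant direction $z$, let $\nabla_z=\partial_z-\partial_zu/u$ act on the coefficients of $P$. Define a biquadratic form over $F$ by
\[
\cQ(sx+z;w)=s^2P(w)+s\,\nabla_zP(w)+\tfrac12\nabla_z^2P(w).
\]
Since $\nabla_z(uf)=u\,\partial_zf$ for every function $f$, we have
\begin{equation}\label{eq:cQ}
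\cQ(\,\cdot\,;x^{[k]})=u\,Q^{[r]} .
\end{equation}
The determinant of $\cQ(\,\cdot\,;w)$ is not divisible by $P$ in $F[w]$. Otherwise $u^4\det Q^{[r]}$ would vanish on all components of $S$ outside the zeros of a small denominator. But it vanishes only on those components which divide $c$, and $S$ is not small. As $\beta$ is a generic point of $\{P=0\}$, the quadric $\cQ(\,\cdot\,;\beta)$ is smooth.

Differentiating \eqref{eq:sq} along $L$ and using $d\beta=0$, we obtain a binary quadratic form $\gamma$ with
\[
\cQ(y;w)=\gamma(y)\,(\beta\wedge w)^2\qquad(y\in L,\ w\in\ell^\perp).
\]
Taking $w=\beta$ shows that $L$ is one of the two lines through $x$ on the quadric $\cQ(\,\cdot\,;\beta)$. So $v$ is algebraic over $F(\beta)$. Taking $w=x^{[k]}$ and using \eqref{eq:cQ} shows that $\gamma$ is proportional to $Q^{[r]}|_L$, hence degenerate. Therefore
\[
(\nabla_vP)^2-2P\,\nabla_v^2P
\]
vanishes on $\ell^\perp$. Over $F(\beta)$, and so also over $F(\beta,v)$, the line $\ell^\perp$ is generic in the pencil of tangent lines at $\beta$. Thus this quartic vanishes on the whole tangent plane. It follows that $\nabla_vP$ vanishes on both rulings of $\{P=0\}$ through $\beta$.

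Let $m$ be either ruling. The directions $z$ with $\nabla_zP|_m=0$ form a linear space defined over $\overline F(m)$, a field of transcendence degree one. This space contains $v$, which has transcendence degree two, so it contains a line of $\PP^2$. Hence $\nabla_1P,\nabla_2P,\nabla_3P$ are proportional on $m$. They are not all multiples of $P$, so they define a rational map on $\{P=0\}$. This map contracts the generic ruling of each family, so it is constant.

On $\{P=0\}$ we thus have $\nabla_zP=\lambda(z)P'$, where the linear form $\lambda$ and the section $P'$ are non-zero and defined over $\overline F$. Now $\lambda(v)\neq0$ because $v$ is generic, and $P'|_m\neq0$ because $m$ is generic. This contradicts $\nabla_vP|_m=0$. \qed

\begin{Conclusion}
Neither case of Proposition \ref{prop:cases} can occur. So there is no sequence with $N/q^2\to\infty$, and Theorem \ref{thm} follows. \qed
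\end{Conclusion}

\section{Lower bound and partial ovoids}\label{s:ex}

The following well-known configuration already shows that the exponent in Theorem \ref{thm} is optimal.

\begin{Example}
Let $L_1,L_2\subset X$ be skew lines defined over $\F_{q^2}$. The Hermitian form $x^{[q]}\cdot y$ pairs them perfectly. So each of the $q^2+1$ rational points of $L_1$ is orthogonal to exactly one rational point of $L_2$, and conversely. The lines joining these pairs lie on $X$ and are pairwise skew.
\end{Example}

\begin{proof}[Proof of Corollary \ref{cor}]
A partial ovoid is a set of points of the quadric no two of which span a line on it. Let $m_n$ be the largest size of a partial ovoid of $Q^-(2n+1,q)$. The quadrangle $Q^-(5,q)$ is dual to $H(3,q^2)$ by \cite[3.2.3]{PT}, so $m_2\leq Cq^2$.

The quadric $Q^-(2n+1,q)$ has $v_n=(q^{n+1}+1)(q^n-1)/(q-1)$ points, each collinear on it with $qv_{n-1}$ others. The members of a partial ovoid which are collinear with a given point, and distinct from it, project injectively to a partial ovoid of $Q^-(2n-1,q)$. Double counting gives $m_nqv_{n-1}\leq v_nm_{n-1}$. Since $v_n\leq2q^{2n}$ and $v_2\geq q^4$, we obtain $m_n\leq m_2v_n/(q^{n-2}v_2)\leq2Cq^n$.
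\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} F.~Bogomolov, M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer (2016), 21--51.

\bibitem{Bo} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{B+} A.~Brosowsky, H.~Du, M.~Krishna, S.~Nair, J.~Page, T.~Ryan, \emph{Maximal skew sets of lines on a Hermitian surface and a modified Bron--Kerbosch algorithm}, arXiv:2211.16580.

\bibitem{Co} K.~Coolsaet, \emph{Some large partial ovoids of $Q^-(5,q)$, for odd $q$}, Des. Codes Cryptogr. \textbf{72} (2014), 119--128.

\bibitem{DKMS} J.~De Beule, A.~Klein, K.~Metsch, L.~Storme, \emph{Partial ovoids and partial spreads in Hermitian polar spaces}, Des. Codes Cryptogr. \textbf{47} (2008), 21--34.

\bibitem{ISX} F.~Ihringer, P.~Sin, Q.~Xiang, \emph{New bounds for partial spreads of $H(2d-1,q^2)$ and partial ovoids of the Ree--Tits octagon}, J. Combin. Theory Ser. A \textbf{153} (2018), 46--53.

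\bibitem{Mi} Y.~Miyaoka, \emph{The maximal number of quotient singularities on surfaces with given numerical invariants}, Math. Ann. \textbf{268} (1984), 159--171.

\bibitem{PRS} J.~Page, T.~Ryan, K.~E.~Smith, \emph{Smooth surfaces with maximal lines}, arXiv:2406.15868.

\bibitem{Pa} R.~Pardini, \emph{Some remarks on plane curves over fields of finite characteristic}, Compositio Math. \textbf{60} (1986), 3--17.

\bibitem{PT} S.~E.~Payne, J.~A.~Thas, \emph{Finite generalized quadrangles}, 2nd ed., European Mathematical Society (2009).

\bibitem{RS} S.~Rams, M.~Sch\"utt, \emph{64 lines on smooth quartic surfaces}, Math. Ann. \textbf{362} (2015), 679--698.

\bibitem{RS3} S.~Rams, M.~Sch\"utt, \emph{112 lines on smooth quartic surfaces (characteristic 3)}, Q. J. Math. \textbf{66} (2015), 941--951.

\bibitem{RS2} S.~Rams, M.~Sch\"utt, \emph{At most 64 lines on smooth quartic surfaces (characteristic 2)}, Nagoya Math. J. \textbf{232} (2018), 76--95.

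\bibitem{SB} N.~I.~Shepherd-Barron, \emph{Unstable vector bundles and linear systems on surfaces in characteristic $p$}, Invent. Math. \textbf{106} (1991), 243--262.

\bibitem{SV} K.-O.~St\"ohr, J.~F.~Voloch, \emph{Weierstrass points and curves over finite fields}, Proc. London Math. Soc. \textbf{52} (1986), 1--19.

\end{thebibliography}

\end{document}
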